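\documentclass[11pt]{amsart}

\usepackage{amsthm,amssymb,amsmath,mathtools,enumerate}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\theoremstyle{plain}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{corollary}[defn]{Corollary}
\newtheorem{conjecture}[defn]{Conjecture}

\theoremstyle{remark}
\newtheorem{remark}[defn]{Remark}
\newtheorem{example}[defn]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\chitop}{\chi_{\mathrm{top}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}

\begin{document}

\title{Norm tori and the holomorphy conjecture in odd order}
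\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Denef's holomorphy conjecture for Igusa's local zeta function fails for characters of every odd order greater than one. For each odd prime $\ell$ we exhibit an isolated hypersurface singularity in $\ell+3$ variables whose monodromy eigenvalues all have order prime to $\ell$, but whose zeta function, twisted by a character of order $\ell$, has a pole in every large residue characteristic. We deduce that the topological form of the conjecture fails for the same orders.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A nonconstant polynomial $f\in\Z[y_1,\dots,y_n]$ with $f(0)=0$ has invariants of the following two kinds.
\begin{enumerate}
\item Its \emph{monodromy eigenvalues}. These are the eigenvalues of monodromy on the cohomology of the Milnor fibers of $f$ at the complex points of $f^{-1}(0)$. They are roots of unity.
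\item Its \emph{Igusa zeta functions}
\[
Z(s,\chi)=\int_{\OO^n}\chi(\ac f)\,|f|^s\,dy,\qquad Z_0(s,\chi)=\int_{(\pi\OO)^n}\chi(\ac f)\,|f|^s\,dy .
\]
\end{enumerate}
In (2), $\OO$ is the ring of integers of a finite extension $K$ of $\Q_p$, with uniformizer $\pi$ and residue field $\Fq$, and $\OO$ has measure $1$. We write $\ac y\in\Fq^\times$ for the residue of $\pi^{-\ord y}y$, and $\chi$ is a character of $\Fq^\times$, extended by $\chi(0)=0$. By a theorem of Igusa \cite{igusa}, both integrals are rational functions of $q^{-s}$.

The purpose of this paper is to show that a character of odd order can produce poles even though its order is invisible in the monodromy eigenvalues. The central result is as follows.

\begin{theorem}[Theorem \ref{thm:eigen}, Theorem \ref{thm:pole}, Theorem \ref{thm:top}]\label{thm:intro}
Let $\ell$ be an odd prime. There is a polynomial $F$ in $\ell+3$ variables with integer coefficients, whose zero scheme over $\C$ is singular only at the origin, with the following properties.
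\begin{enumerate}
\item Every monodromy eigenvalue of $F$ has order prime to $\ell$.
\item For all but finitely many $p$, every finite extension $K$ of $\Q_p$, and every character $\chi$ of order $\ell$, the functions $Z(s,\chi)$ and $Z_0(s,\chi)$ of $F$ have a pole.
\item The twisted topological zeta function $Z^{(\ell)}_{\mathrm{top},0}(s)$ of $F$ has a pole.
\end{enumerate}
\end{theorem}

The polynomial is easy to write down. Put $k=\ell^2$ and $M=16k+1$, and consider the exponent vectors
\begin{gather*}
v_0=(k+1,k,k),\qquad v_1=(4k-1,0,1),\qquad v_2=(0,4k+1,2),\qquad v_3=(1,2,4k+3),\\
b=(3,3,4),\qquad m=(1,1,1).
\end{gather*}
Let $N_t(x)$ be the norm of $x_0+x_1\theta+\dots+x_{\ell-1}\theta^{\ell-1}$ in the algebra defined by $\theta^\ell=t$, that is, the determinant of multiplication by this element. For instance, if $\ell=3$ then $N_t(x)=x_0^3+tx_1^3+t^2x_2^3-3tx_0x_1x_2$. With $z=(z_1,z_2,z_3)$, we take
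\begin{equation}\label{eq:F}
F(z,x)=z^{v_0}+z^{v_1}+z^{v_2}+z^{v_3}+z^bN_{z^m}(x)+\sum_{h=1}^3\lambda_hz_h^M+\sum_{j=0}^{\ell-1}\lambda'_jx_j^M ,
\end{equation}
where the $\lambda_h$ and $\lambda_j'$ are general nonzero integers. The last two sums are there to make the singularity isolated.

Theorem \ref{thm:intro} is a counterexample to the following conjecture, which is the companion of the monodromy conjecture for twisted zeta functions. A recent account of both may be found in \cite{veys-intro}.

\begin{conjecture}[{Denef \cite[Conjecture 4.4.2]{denef-report}}]\label{conj:holo}
Let $f$ be a nonconstant polynomial over a number field. For all but finitely many nonarchimedean completions $K$, if the order of $\chi$ does not divide the order of any monodromy eigenvalue of $f$, then $Z(s,\chi)$ is holomorphic on $\C$.
\end{conjecture}

The topological form of the conjecture makes the same prediction for the function $Z^{(d)}_{\mathrm{top},0}(s)$ of Denef and Loeser \cite{dl}, with $d$ in place of the order of $\chi$. Conjecture \ref{conj:holo} was proved for curves by Veys \cite{veys-curves}, for homogeneous polynomials in three variables by Rodrigues and Veys \cite{rv}, and for Newton nondegenerate surface singularities by Castryck, Ibadula and Lemahieu \cite{cil}. Denef and Veys \cite{dv} showed that it passes from $f$ to $f+y_{n+1}^r$ for $r\geq 3$. The topological form was proved by Lemahieu and Veys \cite{lv} for surfaces which are general for a toric idealistic cluster, and by Artal Bartolo, Gonz\'alez P\'erez, Gonz\'alez Villa and Le\'on Cardenal \cite{aggl} for L\^e--Yomdin surface singularities. Of these works, \cite{cil} is the closest to ours, since there too the question comes down to the vanishing of character sums attached to the faces of a Newton polyhedron.

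By passing to powers of $F$ we reach composite orders.

\begin{theorem}[Corollary \ref{cor:all}]\label{thm:intro2}
Let $d$ be a positive integer with an odd prime factor. Then Conjecture \ref{conj:holo} fails for characters of order $d$, and its topological form fails for $Z^{(d)}_{\mathrm{top},0}$.
\end{theorem}

Thus the conjecture cannot be repaired by restricting it to characters of odd order, or of order prime to some fixed integer. Nor can it be repaired by multiplying the orders of the eigenvalues by a fixed integer, even for isolated singularities. Our construction says nothing about orders which are powers of $2$.

Here is the mechanism, informally. The nonzero level sets of $N_t$ are torsors under a torus of dimension $\ell-1$ which varies with $z$. Multiplication of $x$ by an $\ell$-th root of unity is a translation of these torsors, so their rational cohomology does not detect it. A $p$-adic integral can detect it, because every unit is a norm from an unramified extension, whereas only $\ell$-th powers are norms of units from a totally and tamely ramified extension of degree $\ell$. (That $p$-adic integrals see whether the torsors in a fibration have points is also the principle behind work of Groechenig, Wyss and Ziegler \cite{gwz}.) The exponents in (\ref{eq:F}) are chosen modulo $\ell$ so that this effect survives only on three two-dimensional cones of valuations of $z$. It is absent on their boundary rays, which is where eigenvalues would have to come from.

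\subsection*{Organization}
Section \ref{sect:review} recalls Denef's formula and explains how to rule out eigenvalues by computing $p$-adic integrals. Section \ref{sect:compute} contains the computation. We divide the domain of integration according to valuations, as Denef and Hoornaert \cite{dh} do for nondegenerate polynomials. Since $N_t$ is singular on the torus, their formula does not apply, and we use two torus actions in its place. In Section \ref{sect:cons} we deduce Theorems \ref{thm:intro} and \ref{thm:intro2}.

\section{Zeta functions and monodromy eigenvalues}\label{sect:review}

In this section $f\in\Z[y_1,\dots,y_n]$ is nonconstant and $f(0)=0$. The material is standard, and we refer to Denef's report \cite{denef-report} for background.

\subsection{Review of work of Denef and Loeser}

Fix an embedded resolution $\varphi:Y\to\mathbb{A}^n_\Q$ of $f^{-1}(0)$. Let $E_i$ be the components of $(f\circ\varphi)^{-1}(0)$, and let $N_i$ and $\nu_i-1$ be the multiplicities of $f\circ\varphi$ and $\varphi^*dy$ along $E_i$. For a nonempty set $I$ of indices, let $E_{I,0}^\circ$ be the set of complex points of $\varphi^{-1}(0)$ which lie on $E_i$ precisely for $i\in I$. Let $\mathcal{I}_d$ be the collection of nonempty sets $I$ so that $d$ divides $N_i$ for all $i\in I$.

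\begin{defn}[\cite{dl}]
The \emph{twisted topological zeta function} of $f$ at the origin is
\[
Z^{(d)}_{\mathrm{top},0}(s)=\sum_{I\in\mathcal{I}_d}\chitop(E^\circ_{I,0})\prod_{i\in I}\frac{1}{N_is+\nu_i}.
\]
\end{defn}

\begin{defn}
Let $\mathcal{E}$ be the ring of functions of an integer $e\geq1$ which are finite sums $\sum_j r_j\zeta_j^e$ with $r_j\in\Z$ and $\zeta_j\in\C^\times$. The functions $e\mapsto\zeta^e$ are linearly independent, so $\sum r_j\zeta_j^e\mapsto\sum r_j$ is a well-defined ring homomorphism $\mathcal{E}\to\Z$. We call it \emph{evaluation at $e=0$}.
\end{defn}

Given $K$ and $\chi$, let $K_e$ be the unramified extension of $K$ of degree $e$, and let $\chi_e$ be the composition of $\chi$ with the norm from $\mathbb{F}_{q^e}$ to $\Fq$. It has the same order as $\chi$. We write $Z_0(s,\chi_e)$ for the zeta function over $K_e$.

\begin{theorem}[{Denef \cite{denef-euler}, \cite[\S3]{denef-report}; Denef and Loeser \cite[\S 2]{dl}}]\label{thm:denef}
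Fix $d\geq1$. For all but finitely many $p$, every finite extension $K$ of $\Q_p$, and every character $\chi$ of $\Fq^\times$ of order $d$, there are $c_I\in\mathcal{E}$ so that
\begin{equation}\label{eq:denef}
Z_0(s,\chi_e)=q^{-en}\sum_{I\in\mathcal{I}_d}c_I(e)\prod_{i\in I}\frac{q^e-1}{q^{e(N_is+\nu_i)}-1}
\end{equation}
for all $e\geq 1$, and so that $c_I$ evaluates to $\chitop(E^\circ_{I,0})$ at $e=0$.
\end{theorem}

The number $c_I(e)$ is the alternating trace of the $e$-th power of Frobenius on the compactly supported cohomology of a rank one Kummer sheaf on the reduction of $E^\circ_{I,0}$.

\subsection{Ruling out eigenvalues}

The behaviour of $Z_0(s,\chi)$ as $s\to-\infty$ is governed by monodromy, as Denef showed in \cite{denef-degree}. We need only the following consequence, which we prove directly.

\begin{proposition}\label{prop:limit}
Assume that $n\geq2$ and that $f$ has an isolated singularity at the origin. Let $d>1$, and let $K$ and $\chi$ be as in Theorem \ref{thm:denef}. Suppose that $Z_0(s,\chi_e)\to0$ as $s\to-\infty$ for every $e\geq1$. Then no root of unity of order $d$ is an eigenvalue of the monodromy of $f$ at the origin.
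\end{proposition}

\begin{proof}
Let $s\to-\infty$ in (\ref{eq:denef}) and divide by $q^{-en}(1-q^e)$. This gives
\[
\sum_{I\in\mathcal{I}_d}c_I(e)(1-q^e)^{|I|-1}=0
\]
for all $e\geq1$. Evaluating at $e=0$, we find that $\sum_{d\mid N_i}\chitop(E^\circ_{\{i\},0})=0$. By A'Campo's formula \cite{acampo}, the alternating product of the characteristic polynomials of monodromy is
\[
\prod_i(T^{N_i}-1)^{\chitop(E^\circ_{\{i\},0})},
\]
so it has neither a zero nor a pole at a root of unity of order $d$. The Milnor fiber is connected and has reduced cohomology only in degree $n-1$. The result follows.
\end{proof}

\section{The zeta function of a degenerating norm form}\label{sect:compute}

In this section we compute $Z_0(s,\chi)$ for the polynomial $F$ of (\ref{eq:F}), for characters whose order is divisible by $\ell$.

The linear system spanned by the $M$-th powers of the variables and by the sum of the other terms of $F$ has the origin as its only base point. By Bertini's theorem we may choose nonzero integers $\lambda_h,\lambda_j'$ so that the scheme $F=0$ is smooth away from the origin. We fix such a choice.

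\subsection{The exponents}

Let $\ee_1,\ee_2,\ee_3$ be the standard basis of $\Z^3$, and let
\[
V=\{v_0,v_1,v_2,v_3,M\ee_1,M\ee_2,M\ee_3\}
\]
be the set of exponents of $F(z,0)$. In this section $i$ and $i'$ denote distinct elements of $\{1,2,3\}$.

\begin{defn}
For $a\in\R^3_{>0}$ we put
\[
|a|=a\cdot m,\qquad \alpha(a)=\min_{v\in V}a\cdot v,\qquad \tau(a)=\{v\in V: a\cdot v=\alpha(a)\}.
\]
The \emph{inner triples} are the sets $\{v_0,v_i,v_{i'}\}$. The \emph{outer triples} are the sets $\{v_i,v_{i'},M\ee_h\}$ and the set $\{v_1,M\ee_1,M\ee_2\}$.
\end{defn}

\begin{lemma}\label{lemma:faces}
Let $a\in\R^3_{>0}$ and $\alpha=\alpha(a)$.
\begin{enumerate}
\item If $\tau(a)$ contains none of the $M\ee_h$, then it is contained in an inner triple.
\item If $\tau(a)$ contains some $M\ee_h$, then it is contained in an outer triple, and $a\cdot b>\alpha$.
\item If $v_0\in\tau(a)$, then $\alpha-a\cdot b>\ell\alpha/M+(\ell-1)|a|$.
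\end{enumerate}
\end{lemma}

\begin{proof}
Since $k\geq9$, both $v_1+v_2+v_3=(4k,4k+3,4k+6)$ and $(M,M,M)$ exceed $3v_0$ in every coordinate. So $\tau(a)$ contains at most two of $v_1,v_2,v_3$ and at most two of the $M\ee_h$. This proves (1).

Suppose that $M\ee_h\in\tau(a)$, so that $a_h=\alpha/M$, and let $h',h''$ be the other two indices. Then
\[
\alpha\leq a\cdot v_h\leq\frac{4k+3}{M}\,\alpha+2(a_{h'}+a_{h''})<\frac{\alpha}{3}+2(a_{h'}+a_{h''}).
\]
Hence $a\cdot v_0>a\cdot b>3(a_{h'}+a_{h''})>\alpha$. This proves (2) unless $\tau(a)$ also contains, say, $M\ee_{h'}$. In that case we use that the coordinates of each of $v_1,v_2,v_3$ sum to less than $M/2$. It follows that $a_{h''}(v_i)_{h''}>\alpha/2$ for $i=1,2,3$. Since $(v_2)_1=(v_1)_2=0$ and $(v_1)_3=1$, we get $h''=3$ and $a_3>\alpha/2$. Therefore $v_2,v_3\notin\tau(a)$, as required.

If $v_0\in\tau(a)$ then $\alpha\geq k|a|$, so $(1-\ell/M)\alpha>\frac23\ell^2|a|\geq(\ell+3)|a|$. As $a\cdot b\leq4|a|$, this gives (3).
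\end{proof}

Put $v=(0,1,2)$. The exponents have been chosen to satisfy
\begin{equation}\label{eq:cong}
v_0\equiv\ee_1,\quad v_1\equiv v-m,\quad v_2\equiv v,\quad v_3\equiv v+m,\quad b\equiv v_0+v+2m,\quad M\equiv 1\pmod\ell .
\end{equation}

\begin{lemma}\label{lemma:cong}
The following statements hold.
\begin{enumerate}
\item The inner triples, the outer triples, the triples $\{v_i,v_{i'},b+cm\}$ for $c\in\Z$, and the triples $\{v_0,b,m\}$ and $\{v_0,v_i,m\}$ all have determinant prime to $\ell$.
\item If $\omega\in\Z^3$ and $\omega\cdot v_i=\omega\cdot v_{i'}$, then $\ell$ divides $\omega\cdot m$.
\item The vectors $v_i-v_0$ are primitive.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\ell$ is odd, $v_i-v_{i'}$ is a nonzero multiple of $m$ modulo $\ell$. This gives (2), and shows that $v_i,v_{i'}$ span the same plane as $v,m$ modulo $\ell$. We have $\det(v,m,u)=-u_1+2u_2-u_3$, which equals $-1,2,-1,-1$ for $u=\ee_1,\ee_2,\ee_3,b+cm$ respectively. Together with (\ref{eq:cong}) and $\det(v_1,M\ee_1,M\ee_2)=M^2$, this gives (1). The vectors in (3) are
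\[
(3k-2,-k,1-k),\qquad(-k-1,3k+1,2-k),\qquad(-k,2-k,3k+3).
\]
The first is primitive since $\gcd(k,k-1)=1$. A common divisor of the entries of the second divides $3$ and $3k+1$. The third is primitive since $k$ is odd.
\end{proof}

\begin{defn}
For $i=1,2,3$, let $C_i=\{a\in\R^3_{>0}:\tau(a)=\{v_0,v_i\}\}$. Let $\mathcal{A}$ be the set of integer points $a$ of $C_1\cup C_2\cup C_3$ so that $\ell$ divides $a\cdot v_0$ and $\ell$ does not divide $|a|$.
\end{defn}

\begin{lemma}\label{lemma:cones}
Each $C_i$ is a two-dimensional, relatively open, rational cone, and $\mathcal{A}$ is infinite.
\end{lemma}

\begin{proof}
The set $C_i$ is cut out of the plane $(v_i-v_0)^\perp$ by strict rational linear inequalities, so for the first claim we must show that it is nonempty. Let $a_i=u\in(0,1]$ and let the other two coordinates of $a$ be $1$. Then $2k\leq a\cdot v_0\leq3k+1<a\cdot v_{i'}$ for $i'\neq i$. We have $a\cdot v_i>a\cdot v_0$ at $u=1$, and $a\cdot v_i\leq(4k+3)u+3$ in general. So $a\cdot v_i=a\cdot v_0$ for some $u$, and this $u$ is at least $(2k-3)/(4k+3)>1/3$. Then $Ma_h>3k+1$ for all $h$, so $a\in C_i$.

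Since $v_i-v_0$ is primitive, the lattice $\Lambda=\Z^3\cap(v_i-v_0)^\perp$ surjects onto the corresponding plane in $\mathbb{F}_\ell^3$. Since $v_0,v_i,m$ is a basis modulo $\ell$, there is an $a\in\Lambda$ with $a\cdot v_0\equiv0$ and $a\cdot m\equiv1$. The coset $a+\ell\Lambda$ meets $C_i$ in infinitely many points.
\end{proof}

\begin{example}
If $\ell=3$, then $a=(9,17,9)$ lies in $\mathcal{A}$. Indeed $|a|=35$, the values of $a$ on $v_0,v_1,v_2,v_3$ are $324,324,647,394$, and $M=145$.
\end{example}

\subsection{Two torus actions}\label{sect:tori}

From now on we assume that $p$ is \emph{large}. By this we mean that $p>M$, that $p$ divides none of the $\lambda_h,\lambda_j'$ and none of the determinants in Lemma \ref{lemma:cong}(1) with $0\leq c<\ell$, and that the reduction of $F=0$ modulo $p$ is smooth away from the origin. This excludes finitely many primes.

For nonzero $t\in\pi\OO$ we identify $\OO^\ell$ with $R=\OO[\theta]/(\theta^\ell-t)$. We write $\ord x=\min_j\ord x_j$. The first action comes from the units of $R\otimes K$, and it is available only in the unramified case.

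\begin{lemma}\label{lemma:norm}
Let $\mu=\ord t$.
\begin{enumerate}
\item Suppose that $\ell\nmid\mu$ and $x\neq0$. Then a unique index $j$ minimizes $\ord(x_j^\ell t^j)$, and $N_t(x)\in x_j^\ell t^j(1+\pi\OO)$.
\item Suppose that $\ell\mid\mu$, and let $\rho\geq0$ and $r>\ell\rho+(\ell-1)\mu$ be integers. Then $\{x\in R:\ord N_t(x)=r\}$ is a finite disjoint union of open sets, each of which has the following property. There is an unramified extension $L/K$ of degree at most $\ell$ and a measure preserving action $(\varepsilon,x)\mapsto\varepsilon*x$ of $\OO_L^\times$ on the set so that
\[
N_t(\varepsilon*x)=N_{L/K}(\varepsilon)N_t(x),\qquad\varepsilon*x\equiv x\pmod{\pi^{\rho+1}R}.
\]
Moreover, for each $x$ there is an $x'\in\pi^{\rho+1}R$ so that $\varepsilon*x=x+(\varepsilon-1)x'$ for all $\varepsilon\in\OO^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), $R\otimes K$ is a totally ramified field extension of $K$, in which the nonzero terms $x_j\theta^j$ have distinct valuations. So $x=x_j\theta^j(1+y)$ with $y$ in the maximal ideal. The norm of $1+y$ lies in $1+\pi\OO$, and the norm of $\theta$ is $t$ because $\ell$ is odd.

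In case (2), the ring $R'=\OO[\pi^{-\mu/\ell}\theta]$ is finite and \'etale over $\OO$. It is therefore the product of the rings of integers of unramified extensions $L_1,L_2,\dots$ of $K$, whose degrees sum to $\ell$. We have $\pi^{(\ell-1)\mu/\ell}R'\subseteq R\subseteq R'$. Let $x^{(j)}$ be the component of $x$ in $L_j$. Since $\sum_j[L_j:K]\ord x^{(j)}=r$, some $j$ satisfies
\[
\ord x^{(j)}\geq\rho+1+(\ell-1)\mu/\ell .
\]
We partition our set according to the least such $j$, and we let $\varepsilon\in\OO_{L_j}^\times$ multiply the component $x^{(j)}$, leaving the others unchanged. This is a $K$-linear map whose determinant is the unit $N_{L_j/K}(\varepsilon)$. It changes $x$ by $(\varepsilon-1)x^{(j)}$, and $x^{(j)}R'\subseteq\pi^{\rho+1}R$. All of the claims follow, with $x'=x^{(j)}$.
\end{proof}

The second action moves $z$ as well as $x$. We work on $(\pi\OO)^{\ell+3}$, and we discard the null set on which $z^bN_{z^m}(x)=0$.

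\begin{defn}
To a point $(z,x)$ we attach $a=(\ord z_1,\ord z_2,\ord z_3)$ and the integers
\[
\alpha=\alpha(a),\qquad\beta=\ord\big(z^bN_{z^m}(x)\big),\qquad\gamma=M\ord x,\qquad o=\min(\alpha,\beta,\gamma).
\]
The \emph{leading value} $\widetilde F(z,x)\in\Fq$ is the residue of $\pi^{-o}F(z,x)$. It may be zero.
\end{defn}

Let $\Omega(a,\rho,c)$ be the set of points with given $a$ so that $\ord x=\rho$, and so that $c$ is the least index with $\ord x_c=\rho$. On this set, Hensel's lemma gives a unique factorization of polynomials
\[
x_0+x_1\theta+\dots+x_{\ell-1}\theta^{\ell-1}=\pi^\rho\,U(\theta)P(\theta).
\]
Here $P$ is monic of degree $c$ with $P\equiv\theta^c\pmod\pi$, and $U=\sum_{j=0}^{\ell-1-c}U_j\theta^j\in\OO[\theta]$ has $U_0\in\OO^\times$. Every such pair $(U,P)$ occurs. The Jacobian of $(U,P)\mapsto UP$ is, up to sign, the resultant of $P$ and $U$, which is a unit. So $(z,U,P)$ are coordinates on $\Omega(a,\rho,c)$ in which the measure is a constant multiple of the product measure.

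\begin{defn}
Let $G$ be the group of triples $g=(w,u,\sigma)\in(\OO^\times)^3\times(\OO^\times)^{\ell-c}\times\OO^\times$ so that $\sigma^\ell=w^m$. It acts on $\Omega(a,\rho,c)$, preserving the measure, by
\[
z_h\longmapsto w_hz_h,\qquad U_j\longmapsto u_jU_j,\qquad P(\theta)\longmapsto\sigma^cP(\theta/\sigma).
\]
\end{defn}

To first order, the norm form behaves like a single monomial under this action.

\begin{lemma}\label{lemma:orbit}
The action of $G$ preserves $\alpha$, $\beta$ and $\gamma$. For each $(z,x)\in\Omega(a,\rho,c)$ there are $A_{v},B,B'_j\in\OO$ and a polynomial $Q$ over $\OO$ so that
\begin{equation}\label{eq:orbit}
\pi^{-o}F(g\cdot(z,x))=\sum_{v\in V}A_vw^v+B\,w^{b+cm}u_0^\ell+\sum_{j}B'_ju_j^M+\pi Q(w,u,\sigma).
\end{equation}
The coefficient $A_v$ is a unit if and only if $\alpha=o$ and $v\in\tau(a)$. The coefficient $B$ is a unit if and only if $\beta=o$. If $\gamma=o$ then $B'_0$ is a unit, and otherwise none of the $B'_j$ is a unit.
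\end{lemma}

\begin{proof}
Put $t=z^m$. The action replaces $t$ by $\sigma^\ell t$. Substituting $\sigma\theta$ for $\theta$ shows that
\[
N_{\sigma^\ell t}\big(\sigma^cP(\theta/\sigma)\big)=\sigma^{c\ell}N_t(P)=w^{cm}N_t(P).
\]
The polynomial $N_t(U)-U_0^\ell\in\Z[t,U]$ is divisible by $t$, and $t\in\pi\OO$. So $\beta$ is preserved, and the norm term contributes to (\ref{eq:orbit}) as stated, with $B=\pi^{\ell\rho-o}z^bU_0^\ell N_t(P)$. Since $P\equiv\theta^c\pmod\pi$, the terms $\lambda'_jx_j^M$ contribute as stated, with $B'_j=\pi^{\gamma-o}\lambda'_{c+j}U_j^M$. The remaining claims are clear.
\end{proof}

\subsection{Reduction to leading values}

We first show that the locus where the leading value vanishes does not contribute. Here and below, integrals are taken for $\operatorname{Re}s>0$, where they converge absolutely.

\begin{proposition}\label{prop:leading}
If $\chi$ is nontrivial, then
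\[
Z_0(s,\chi)=\int_{(\pi\OO)^{\ell+3}}\chi(\widetilde F)\,q^{-so}\,dz\,dx .
\]
\end{proposition}

\begin{proof}
We use the following principle. Suppose that a power of the group $1+\pi\OO$ acts on a measurable set, preserving the measure and the function $o$. Write its elements as $g=1+\pi y$, where $y$ is a vector over $\OO$. Suppose that at each point of the set,
\begin{equation}\label{eq:hensel}
\pi^{-o}F(g\cdot(z,x))=\pi^{-o}F(z,x)+\pi\Phi(y),
\end{equation}
where $\Phi$ is a restricted power series over $\OO$ whose reduction is a nonzero linear form. By Hensel's lemma the left side of (\ref{eq:hensel}) is then uniformly distributed in its residue class. Since $\int_{\pi\OO}\chi(\ac y)|y|^sdy=0$, the average of $\chi(\ac F)|F|^s$ over the orbit is $\chi(\widetilde F)q^{-so}$. So the two integrals agree on the set.

Let $W$ be the set of points with $\alpha=\beta=\gamma$ and $v_0\in\tau(a)$. On $\Omega(a,\rho,c)\setminus W$ we use the subgroup of $G$ of elements congruent to $1$ modulo $\pi$. It has coordinates $w$ and $u$, and $\sigma=(w^m)^{1/\ell}$ is given by the binomial series. By (\ref{eq:orbit}), it is enough to show that the first three terms on the right side of (\ref{eq:orbit}) have nonzero gradient modulo $\pi$ at the identity, with respect to $(w,u_0)$. This gradient is a linear combination, with unit coefficients, of the following nonempty list of vectors:
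\[
(v,0)\ \text{ for }v\in\tau(a),\text{ if }\alpha=o;\qquad(b+cm,\ell),\text{ if }\beta=o;\qquad(0,M),\text{ if }\gamma=o.
\]
We claim that the list is linearly independent modulo $p$. By Lemma \ref{lemma:faces}, $\tau(a)$ is independent, and $b+cm$ is nonzero modulo $p$. This settles the claim unless $\alpha=\beta=\gamma$. In that case $\tau(a)$ contains none of the $M\ee_h$, by Lemma \ref{lemma:faces}(2) and the inequality $\beta\geq a\cdot b$. It does not contain $v_0$ because we are outside $W$. So $\tau(a)\cup\{b+cm\}$ lies in one of the independent triples $\{v_i,v_{i'},b+cm\}$, and the claim follows.

On $W$ we fix $z$, and we put $\rho=\alpha/M$ and $r=\alpha-a\cdot b$. The conditions on $x$ are $\ord x=\rho$ and $\ord N_{z^m}(x)=r$. By Lemma \ref{lemma:faces}(3), $r>\ell\rho+(\ell-1)|a|$. If $\ell\nmid|a|$, there is no such $x$, by Lemma \ref{lemma:norm}(1). If $\ell\mid|a|$, we let $\varepsilon=1+\pi y$ act as in Lemma \ref{lemma:norm}(2), which preserves both conditions. It multiplies the unit $\pi^{-o}z^bN_{z^m}(x)$ by $\varepsilon^{[L:K]}$, and it changes each $\pi^{-o}x_j^M$ by an element of $\pi^2\OO[y]$. Since $[L:K]\leq\ell<p$, condition (\ref{eq:hensel}) holds.
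\end{proof}

\subsection{Cancellation outside three cones}

Now assume that $\ell$ divides the order of $\chi$. If $D$ is prime to $\ell$, then there is a unit $\zeta\in\OO^\times$ whose residue satisfies $\chi(\bar\zeta)^D\neq1$. Hence the integral of $\chi(\widetilde F)$ vanishes on any set which, for each unit $\zeta$, has a measure preserving bijection multiplying $\widetilde F$ by $\bar\zeta^D$. We will find such bijections on most of the domain. To state the result, put
\[
\kappa(a)=a\cdot(v_0-b)-\tfrac{\ell-3}{2}\,a\cdot m .
\]
This is a linear form with positive integer coefficients. For $0\leq j<\ell$, put
\[
S_{i,j}(\chi)=\sum_{y\in(\Fq^\times)^3}\ \sum_{\xi\in\Fq^\times}\chi\big(y^{v_0}+y^{v_i}+y^{b+jm}\xi^\ell\big).
\]
If $a\in\Z^3_{>0}$ and $\ell\nmid|a|$, let $j(a)\in\{0,\dots,\ell-1\}$ be the solution of
\begin{equation}\label{eq:j}
a\cdot(b+j(a)m)\equiv a\cdot v_0\pmod\ell .
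\end{equation}

\begin{theorem}\label{thm:formula}
If $p$ is large and $\ell$ divides the order of $\chi$, then
\[
Z_0(s,\chi)=q^{-(\ell+7)/2}\sum_{i=1}^3\ \sum_{\substack{a\in C_i\cap\Z^3\\ \ell\nmid|a|}}S_{i,j(a)}(\chi)\,q^{-\kappa(a)-s\,a\cdot v_0}.
\]
\end{theorem}

\begin{proof}
We apply Proposition \ref{prop:leading} and divide the domain into four parts. Let $X'$ be the set where $\alpha=o$ and $\tau(a)$ contains some $M\ee_h$. Let $X''$ be the set where $\alpha=\beta=o$ and $v_0\in\tau(a)$. These are disjoint by Lemma \ref{lemma:faces}(2).

Whenever we choose one of the triples in Lemma \ref{lemma:cong}(1), we write $\eta$ for its determinant and put $D=M\eta$, which is prime to $\ell$. By Cramer's rule there is an $\omega\in\Z^3$ taking any prescribed multiples of $\eta$ as its values on the triple. We write $\zeta^\omega=(\zeta^{\omega_1},\zeta^{\omega_2},\zeta^{\omega_3})$.

\smallskip
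\emph{Part 1: the set $X'$.} Fix $a$. By Lemma \ref{lemma:faces}(2), $\beta>\alpha$ for every $x$, so the only condition on $x$ is $\gamma\geq\alpha$. Choose an outer triple containing $\tau(a)$, and let $\omega$ take the value $D$ on all of it. The map $(z,x)\mapsto(\zeta^\omega z,\zeta^\eta x)$ multiplies $\widetilde F$ by $\bar\zeta^D$. So $X'$ contributes zero.

\smallskip
\emph{Part 2: the complement of $X'\cup X''$.} This is a disjoint union of $G$-invariant sets, each obtained by fixing $\beta$ in some $\Omega(a,\rho,c)$. Consider one of them. If $\alpha=o$, choose $i,i'$ so that $\tau(a)\subseteq\{v_0,v_i,v_{i'}\}$, which is possible by Lemma \ref{lemma:faces}(1). If $\alpha>o$, choose $i,i'$ arbitrarily. If $\beta>o$, we use the triple $\{v_0,v_i,v_{i'}\}$ and require
\begin{equation}\label{eq:omega}
\omega\cdot v_i=\omega\cdot v_{i'}=\omega\cdot v_0=D.
\end{equation}
If $\beta=o$, then $A_{v_0}$ is not a unit, since we are outside $X''$. In this case we use the triple $\{v_i,v_{i'},b+cm\}$ and require
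\[
\omega\cdot v_i=\omega\cdot v_{i'}=D,\qquad\omega\cdot(b+cm)=D-\ell\eta .
\]
In both cases $\ell$ divides $\omega\cdot m$ by Lemma \ref{lemma:cong}(2), so
\begin{equation}\label{eq:g}
g=\big(\zeta^\omega,\ (\zeta^\eta,\dots,\zeta^\eta),\ \zeta^{\omega\cdot m/\ell}\big)
\end{equation}
is an element of $G$. By Lemma \ref{lemma:orbit} it multiplies $\widetilde F$ by $\bar\zeta^D$. So this part contributes zero.

\smallskip
\emph{Part 3: the subset of $X''$ where $\ell\mid|a|$.} Fix $a$ and put $r=\alpha-a\cdot b$. The conditions on $x$ are
\begin{equation}\label{eq:cond}
\ord N_{z^m}(x)=r,\qquad\ord x\geq\alpha/M .
\end{equation}
Write $\widetilde F=H+H'$, where $H'\neq0$ is the residue of $\pi^{-\alpha}z^bN_{z^m}(x)$. By Lemma \ref{lemma:faces}(3) we may apply Lemma \ref{lemma:norm}(2) with $\rho=\lfloor\alpha/M\rfloor$, for each fixed $z$. The resulting action preserves (\ref{eq:cond}) and fixes $H$, which depends only on $z$ and on $x$ modulo $\pi^{\rho+1}$. It multiplies $H'$ by the residue of $N_{L/K}(\varepsilon)$, which is uniformly distributed in $\Fq^\times$. Therefore we may replace $\chi(\widetilde F)$ in the integral by
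\[
\frac1{q-1}\sum_{y\in\Fq^\times}\chi(H+y)=-\frac{\chi(H)}{q-1}.
\]
Our set is again a union of $G$-invariant subsets of the sets $\Omega$. Choose an inner triple containing $\tau(a)$, and let $\omega$ satisfy (\ref{eq:omega}). The element (\ref{eq:g}) multiplies $H$ by $\bar\zeta^D$. So this part contributes zero.

\smallskip
\emph{Part 4: the subset of $X''$ where $\ell\nmid|a|$.} Fix $a$, and put $r=\alpha-a\cdot b$ and $\mu=|a|$. By Lemma \ref{lemma:norm}(1), the first condition in (\ref{eq:cond}) says that $\ord x_j\geq(r-j\mu)/\ell$ for all $j$, with equality for $j=j(a)$. By Lemma \ref{lemma:faces}(3) it implies that $\ord x>\alpha/M$. So the second condition is automatic, $x$ lies in $(\pi\OO)^\ell$, and $\gamma>o$. Putting $y_h=\ac z_h$ and $\xi=\ac x_{j(a)}$, we obtain
\[
\widetilde F=\sum_{v\in\tau(a)}y^v+y^{b+j(a)m}\xi^\ell .
\]
The integers $r-j\mu$ for $0\leq j<\ell$ run through all classes modulo $\ell$, so
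\[
\sum_{j=0}^{\ell-1}\left\lceil\frac{r-j\mu}{\ell}\right\rceil=r-\frac{(\ell-1)(\mu-1)}2 .
\]
Hence the set on which $(y,\xi)$ takes a given value has measure
\[
q^{-\mu-3}\cdot q^{-r+(\ell-1)(\mu-1)/2-1}=q^{-\kappa(a)-(\ell+7)/2}.
\]
By Lemma \ref{lemma:cong}(2), $\tau(a)$ contains at most one of $v_1,v_2,v_3$, and by Lemma \ref{lemma:faces}(2) it contains none of the $M\ee_h$. If $\tau(a)=\{v_0\}$, we use the triple $\{v_0,b,m\}$ and take $\omega$ with $\omega\cdot v_0=\omega\cdot b=D$ and $\omega\cdot m=0$. The substitution $y\mapsto\bar\zeta^\omega y$ shows that the sum over $(y,\xi)$ is zero. Otherwise $a$ lies in some $C_i$, and the sum is $S_{i,j(a)}(\chi)$.
\end{proof}

To sum the series, choose generators $n_i,n_i'\in\ell\Z^3$ of the two boundary rays of $C_i$, and let $\Pi_i$ be the set of integer points of the parallelogram $(0,1]n_i+(0,1]n_i'$. Put $L_s(a)=\kappa(a)+s\,a\cdot v_0$.

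\begin{corollary}\label{cor:degree}
If $p$ is large and $\ell$ divides the order of $\chi$, then $Z_0(s,\chi)\to0$ as $s\to-\infty$.
\end{corollary}

\begin{proof}
Every integer point of $C_i$ is uniquely the sum of a point of $\Pi_i$ and a nonnegative integer combination of $n_i$ and $n_i'$. The condition $\ell\nmid|a|$ and the index $j(a)$ depend only on $a$ modulo $\ell$. So Theorem \ref{thm:formula} gives
\begin{equation}\label{eq:rational}
Z_0(s,\chi)=q^{-(\ell+7)/2}\sum_{i=1}^3\frac{\sum_{a\in\Pi_i,\ \ell\nmid|a|}S_{i,j(a)}(\chi)\,q^{-L_s(a)}}{(1-q^{-L_s(n_i)})(1-q^{-L_s(n_i')})}.
\end{equation}
The $i$-th denominator has degree $(n_i+n_i')\cdot v_0$ in $q^{-s}$. Since $n_i\cdot v_0$ and $n_i'\cdot v_0$ are positive, the only point of $\Pi_i$ which reaches this degree is $n_i+n_i'$. That point is missing from the numerator, because it lies in $\ell\Z^3$.
\end{proof}

\subsection{Specialization to characters of order $\ell$}

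When $\chi$ has order exactly $\ell$, the sums $S_{i,j}(\chi)$ can be evaluated, and there is no further cancellation.

\begin{lemma}\label{lemma:jacobi}
Let $\chi$ have order $\ell$, and let $a\in C_i\cap\Z^3$ with $\ell\nmid|a|$. Then $S_{i,j(a)}(\chi)$ equals $q(q-1)^2$ if $a\in\mathcal{A}$, and is zero otherwise.
\end{lemma}

\begin{proof}
Put $j=j(a)$. By (\ref{eq:cong}), $b+jm\equiv v_0+v_i+j'm\pmod\ell$ for some $j'$. Pairing with $a$ and using (\ref{eq:j}), we find that $j'|a|\equiv-a\cdot v_0$. So $j'\equiv0$ if and only if $a\in\mathcal{A}$. Put
\[
X=y^{v_i-v_0},\qquad Y=y^{b+jm-v_0}\xi^\ell ,
\]
so that the summand of $S_{i,j}(\chi)$ is $\chi(y^{v_0})\chi(1+X+Y)$.

Suppose that $j'\not\equiv0$. We claim that the homomorphism
\[
(X,Y,y^{v_0}):(\Fq^\times)^4\longrightarrow\Fq^\times\times\Fq^\times\times\Fq^\times/(\Fq^\times)^\ell
\]
is surjective. Its image contains $1\times(\Fq^\times)^\ell\times1$, and $X$ is surjective by Lemma \ref{lemma:cong}(3). So the cokernel is killed by $\ell$, and we may check the claim modulo $\ell$-th powers. There it holds because $v_i-v_0$, $v_i+j'm$ and $v_0$ are independent modulo $\ell$. Summing first over the last factor, we get $S_{i,j}(\chi)=0$.

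Suppose that $j'\equiv0$. Then $\chi(y^{v_0})=\chi(Y/X)$. The same argument shows that $(X,Y)$ maps onto $(\Fq^\times)^2$, so
\[
S_{i,j}(\chi)=(q-1)^2\sum_{Y\in\Fq^\times}\chi(Y)\sum_{X\in\Fq^\times}\chi\Big(1+\frac{1+Y}{X}\Big).
\]
The inner sum is $q-1$ if $Y=-1$, and $-1$ otherwise. The double sum is therefore $q\chi(-1)$, and $\chi(-1)=1$ because $\ell$ is odd.
\end{proof}

Combining Lemma \ref{lemma:jacobi} with Theorem \ref{thm:formula} gives the main result of this section.

\begin{theorem}\label{thm:explicit}
If $p$ is large and $\chi$ has order $\ell$, then
\[
Z_0(s,\chi)=(q-1)^2q^{-(\ell+5)/2}\sum_{a\in\mathcal{A}}q^{-\kappa(a)-s\,a\cdot v_0}.
\]
\end{theorem}

\section{Counterexamples to the holomorphy conjecture}\label{sect:cons}

In this section we read off the eigenvalues and the poles of $F$ from the formulas of Section \ref{sect:compute}.

\subsection{Characters of odd prime order}

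\begin{theorem}\label{thm:eigen}
Every monodromy eigenvalue of $F$ has order prime to $\ell$.
\end{theorem}

\begin{proof}
At the points of $F^{-1}(0)$ other than the origin, $F$ is a submersion and the only eigenvalue is $1$. Let $d$ be a multiple of $\ell$. Choose a large prime $p\equiv1\pmod d$ to which Theorem \ref{thm:denef} applies, and a character $\chi$ of $\mathbb{F}_p^\times$ of order $d$. Corollary \ref{cor:degree} applies to every $\chi_e$. By Proposition \ref{prop:limit}, there is no eigenvalue of order $d$ at the origin.
\end{proof}

\begin{theorem}\label{thm:pole}
If $p$ is large and $\chi$ has order $\ell$, then $Z_0(s,\chi)$ and $Z(s,\chi)$ have a pole.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:explicit} and Lemma \ref{lemma:cones}, $Z_0(s,\chi)$ is a power series in $T=q^{-s}$ with infinitely many nonzero coefficients. It is a rational function of $T$, so it has a pole at some $T\in\C^\times$, and hence at some $s\in\C$.

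Now consider a nonzero residue class in $\OO^{\ell+3}$. If the reduction of $F$ does not vanish there, then the class contributes a constant to $Z(s,\chi)$. If it does vanish, then it is smooth there. So $F$ is uniformly distributed in $\pi\OO$ on the class, and the contribution is zero. Thus $Z(s,\chi)-Z_0(s,\chi)$ is constant.
\end{proof}

There are infinitely many primes $p\equiv1\pmod\ell$, and $\mathbb{F}_p^\times$ has a character of order $\ell$ for each of them. So Theorems \ref{thm:eigen} and \ref{thm:pole} contradict Conjecture \ref{conj:holo} over $\Q$. We turn to the topological form.

\begin{theorem}\label{thm:top}
The twisted topological zeta function of $F$ is
\[
Z^{(\ell)}_{\mathrm{top},0}(s)=\sum_{i=1}^3\frac{\#(\Pi_i\cap\mathcal{A})}{L_s(n_i)\,L_s(n_i')}.
\]
In particular, it has a pole.
\end{theorem}

\begin{proof}
Fix an integer $s\geq1$, a large prime $q=p\equiv1\pmod\ell$ to which Theorem \ref{thm:denef} applies, and a character $\chi$ of order $\ell$. For an integer $A\geq1$, put $[A]=1+q^e+\dots+q^{e(A-1)}\in\mathcal{E}$. By (\ref{eq:denef}), (\ref{eq:rational}) and Lemma \ref{lemma:jacobi}, both sides of
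\[
q^{-e(\ell+3)}\sum_{I\in\mathcal{I}_\ell}\frac{c_I(e)}{\prod_{i\in I}[N_is+\nu_i]}
=q^{-e(\ell+5)/2}\sum_{i=1}^3\ \sum_{a\in\Pi_i\cap\mathcal{A}}\frac{q^{eL_s(n_i+n_i'-a)}}{[L_s(n_i)]\,[L_s(n_i')]}
\]
are equal to $Z_0(s,\chi_e)$ for all $e\geq1$. After clearing denominators this is an identity in $\mathcal{E}$. Evaluation at $e=0$ sends $[A]$ to $A$, so it gives the stated formula for every integer $s\geq1$, and hence as rational functions.

The right side is positive at $s=1$, because $\mathcal{A}$ is nonempty and so meets some $\Pi_i$. It tends to zero as $s\to\infty$. It is therefore not a polynomial.
\end{proof}

This completes the proof of Theorem \ref{thm:intro}.

\subsection{Characters of composite order}

\begin{corollary}\label{cor:all}
Let $d$ be a positive multiple of the odd prime $\ell$, and let $f=F^{d/\ell}$. Then $d$ does not divide the order of any monodromy eigenvalue of $f$. However, the function $Z^{(d)}_{\mathrm{top},0}(s)$ of $f$ has a pole, and so does $Z(s,\chi)$ whenever $p$ is large and $\chi$ has order $d$.
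\end{corollary}

\begin{proof}
Put $d'=d/\ell$. A Milnor fiber of $f$ consists of $d'$ copies of the Milnor fiber of $F$ at the same point. Monodromy permutes them cyclically, and its $d'$-th power acts on each as the monodromy of $F$. So if $\zeta$ is an eigenvalue for $f$, then $\zeta^{d'}$ is an eigenvalue for $F$. If $d$ divided the order of $\zeta$, then $\ell$ would divide the order of $\zeta^{d'}$, contradicting Theorem \ref{thm:eigen}.

The function $Z(s,\chi)$ of $f$ is the function $Z(d's,\chi^{d'})$ of $F$, and $\chi^{d'}$ has order $\ell$. Likewise, $Z^{(d)}_{\mathrm{top},0}(s)$ for $f$ is $Z^{(\ell)}_{\mathrm{top},0}(d's)$ for $F$. We conclude by Theorems \ref{thm:pole} and \ref{thm:top}.
\end{proof}

\begin{remark}
The number of variables in our examples grows with $\ell$. This is inherent in the method, because an algebraic torus with an automorphism of order $\ell$ has dimension at least $\ell-1$. We do not know whether Conjecture \ref{conj:holo} holds for characters of prime order $\ell$ when $\ell$ is large compared to the number of variables.
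\end{remark}

\end{document}
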